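\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\rist}{\operatorname{rist}}
\begin{document}

\title{Isoperimetric profiles and random walks on cyclic Neumann--Segal groups and on the Grigorchuk group}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the $L^2$-isoperimetric profile and the return probability of cyclic Neumann--Segal groups and of their permutation wreath products with $\mathbb Z$. The defining sequence may be bounded or grow at any rate, provided it does not oscillate across the rate $2^{n/2}$. We also determine the $L^1$-profile, up to constants for constant and for rapidly growing sequences, and up to an arbitrarily small loss in the exponent otherwise. The same proof shows that the first Grigorchuk group has return probability $\simeq\exp(-\sqrt t)$ and F\o lner function $\exp(r^{2+o(1)})$.
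\end{abstract}

\section{Introduction}

The isoperimetric profiles $\Lambda_{1,G},\Lambda_{2,G}$ and the return probability $\Phi_G$ quantify the amenability of a finitely generated group $G$ (see Section \ref{s-prof}). One would like to read them off from the structure of $G$. This has been done for polycyclic groups, for wreath products \cite{Er}, and for groups built to have a prescribed profile \cite{BZ}. For groups acting on rooted trees, the known upper and lower bounds are often far apart \cite{Br,EZ}.

Saloff-Coste and Zheng \cite{SZ} studied the cyclic Neumann--Segal group $\Gamma$ attached to a sequence of even integers $(l_n)$, together with its extension $\mathbb Z\wr_{\mathcal S}\Gamma$. They determined the three invariants of the extension when the $l_n$ are strictly increasing powers of $2$ \cite[Theorem 6.15, Corollary 6.16]{SZ}. For $\Gamma$ itself, they found the leading term of the logarithm of the profiles when $l_n=2^{1+\lfloor n^\gamma\rfloor}$, $\gamma\ge1$ \cite[Theorem 6.14]{SZ}. For slowly growing sequences, their bounds on $\Lambda_2$ are a square apart. The lower bound is the inverse square of the diameter of a Schreier graph, and the upper bound is the inverse of its resistance. We show that the resistance gives the truth, and we treat $\Gamma$ as well as its extension.

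Assume that $l_n\ge4$ for all large $n$, and set $V_n=l_1\cdots l_n$. Call the sequence
\begin{itemize}
\item \emph{slow} if $l_n\le C2^{n/2}$ for all $n$;
\item \emph{fast} if $l_j2^{-j/2}\le Cl_n2^{-n/2}$ for all $j\le n$.
\end{itemize}
These two classes contain every subexponential sequence, however irregular, and every sequence for which $l_{n+1}/l_n$ eventually stays on one side of $\sqrt2$. Let $G$ be $\Gamma$ or $\mathbb Z\wr_{\mathcal S}\Gamma$. Put $\chi(r)=1$ if $G=\Gamma$ and $(l_n)$ is bounded, and $\chi(r)=\log r$ otherwise. For large $r$, set
\begin{equation}\label{W}
W(r)=\begin{cases}
V_n\,\chi(r),\quad n=\lfloor2\log_2r\rfloor,&\text{in the slow case},\\
V_n\,r\log r,\quad n=\max\{k:l_1,\dots,l_k\le r\},&\text{in the fast case}.
\end{cases}
\end{equation}
Our main result, Theorem \ref{main}, states that
\begin{equation}\label{result}
\begin{aligned}
\Lambda_{2,G}(v)&\asymp R(v)^{-2},& R(v)&=\inf\{r:W(r)\ge\log v\},\\
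-\log\Phi_G(t)&\asymp t/r_t^2,& r_t&=\inf\{r:r^2W(r)\ge t\}.
\end{aligned}
\end{equation}
Moreover $\Lambda_{1,G}=\Lambda_{2,G}^{1/2+o(1)}$. We have $\Lambda_{1,G}^2\asymp\Lambda_{2,G}$ when the sequence is constant, and when $l_{n+1}\ge\theta l_n$ with $\theta>\sqrt2$. For instance, if $l_n=l\ge4$ for all $n$, then
\[
\Lambda_{1,\Gamma}(v)^2\asymp\Lambda_{2,\Gamma}(v)\asymp(\log v)^{-1/\log_2l},\qquad
-\log\Phi_\Gamma(t)\asymp t^{\log l/\log 2l}.
\]

The proof also applies to the first Grigorchuk group $\mathfrak G$. It gives
\begin{equation}\label{grig}
\Lambda_{2,\mathfrak G}(v)\asymp\frac1{\log v},\quad-\log\Phi_{\mathfrak G}(t)\asymp\sqrt t,\quad
e^{c_\epsilon r^{2-\epsilon}}\le\mbox{F\o l}_{\mathfrak G}(r)\le e^{Cr^2}
\end{equation}
for every $\epsilon>0$. The best earlier lower bound on $\mbox{F\o l}_{\mathfrak G}$ that we know is $e^{cr}$, due to Erschler and Zheng \cite{EZ}. The upper bound $\exp(r^{2+\epsilon})$ follows from work of Matte Bon \cite{MB1,MB2}.

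Two questions remain. We do not obtain matching bounds for sequences that are neither slow nor fast. Outside the two cases named above, we do not remove the $o(1)$ from the estimate of $\Lambda_1$. The bubble groups of \cite{SZ,SZ2} are not considered here.

What is new is the lower bounds on the profiles. The upper bounds use product test functions, as in \cite{JNS} and \cite[Propositions 6.9, 6.11]{SZ}. Commuting rigid stabilizers were used for lower bounds in \cite{SZ,EZ}, where one pays for their full word length. Section \ref{s-smooth} is suggested by Shalom's splitting of cocycles on products \cite{Sh} and uses Pisier's martingale cotype argument \cite{Pi}. The sampling in Section \ref{s-low} is a relative of the pinning lemma \cite{Mo}.

Here is the plan. An almost invariant measure has a marginal at each vertex of the tree, and Section \ref{s-prel} shows that the distance between these marginals essentially at most doubles from one level to the next. Sections \ref{s-smooth} and \ref{s-sharp} replace this factor $2$ first by $\sqrt2+o(1)$ and then by $\sqrt2$. Section \ref{s-low} turns this into lower bounds on the profiles, Section \ref{s-up} gives the upper bounds, and Section \ref{s-main} contains the main theorem and examples.

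\section{Preliminaries}\label{s-prel}

\subsection{Isoperimetric profiles and return probability}\label{s-prof}

We write $f\asymp g$ if $f/g$ is bounded above and below by positive constants for large arguments. For $1\le p\le2$ and finite measures on a countable set, put $d_p(\mu,\mu')=\|\mu^{1/p}-\mu'^{1/p}\|_p$. Taking images does not increase $d_p$. For probability measures,
\begin{equation}\label{dist}
\begin{gathered}
d_p^p\le d_1\le4d_p,\\
|\mu(f)-\mu'(f)|\le d_2(\mu,\mu')\left(\|f\|_{L^2(\mu)}+\|f\|_{L^2(\mu')}\right).
\end{gathered}
\end{equation}
Also $1-d_2^2/2$ is multiplicative under products, so $d_2^2$ is subadditive.

Fix a finite symmetric generating set of $G$. For $p=1,2$, let $\Lambda_{p,G}(v)$ be the infimum of $\max_sd_p(s\mu,\mu)^p$, where $s$ runs over the generators, and the infimum is over probability measures $\mu$ on $G$ with $|\operatorname{supp}\mu|\le v$. This agrees with the definition in \cite{SZ} up to constant factors. By (\ref{dist}), $\Lambda_1^2\le16\Lambda_2$. Set $\mbox{F\o l}_G(r)=\min\{v:\Lambda_{1,G}(v)\le1/r\}$.

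Let $\Phi_G(t)$ be the return probability of the lazy simple random walk at time $2t$. We use the standard bounds \cite{Co,CG}: for large $v$,
\begin{equation}\label{heat}
\Phi_G(t)\ge v^{-1}e^{-Ct\Lambda_2(v)},\qquad
\Phi_G(t)\le C/v\ \text{ if }\ t\Lambda_2(v)\ge C\log v.
\end{equation}

\subsection{Groups acting on trees}

Let $X_j=\mathbb Z/l_j\mathbb Z$, and write $y$ for the letter $l_j/2$ of any $X_j$. Let $\mathcal T_j$ be the tree of words $x_{j+1}\cdots x_{j+m}$, $x_i\in X_i$; we call $m$ the depth. Groups act on the left, sections are defined by $g(zw)=g(z)\,g|_z(w)$, and $[g,h]=ghg^{-1}h^{-1}$. Let $\alpha_j$ add $1$ to the first letter of the words of $\mathcal T_j$, and let $a=\alpha_j^{l_{j+1}/2}$ be the half-turn.

We consider groups $\Gamma_j=\langle\alpha_j,S_j\rangle$ and put $\Gamma=\Gamma_0$. Each $s\in S_j$ fixes the first letter and has trivial sections at all letters other than $0,y$. We write $s=(s|_0,s|_y)$. There are two cases.
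\begin{itemize}
\item \emph{Cyclic Neumann--Segal groups}: $S_j=\{\beta_j^{\pm1}\}$, with $\beta_j=(\beta_{j+1},\alpha_{j+1})$.
\item \emph{The Grigorchuk group}: $l_j=2$ and $S_j=\{b,c,d\}$, with $b=(c,a)$, $c=(d,a)$, $d=(b,1)$.
\end{itemize}
In both cases $s\mapsto s|_{0^m}$ maps $S_j$ onto $S_{j+m}$. The section $s|_{0^{m-1}y}$ lies in $\{1,\alpha_{j+m}^{\pm1}\}$, and it equals $\alpha_{j+m}$ for some $s$. All other sections at depth $m$ are trivial. We drop the index $j$ when it is clear. In the Neumann--Segal case we assume until Remark \ref{twos} that all $l_j\ge4$.

Let $\mathcal S$ be the orbit of $0^\infty$, that is, the set of eventually zero sequences. The group $\mathbb Z\wr_{\mathcal S}\Gamma$ is generated by $\Gamma$ and the lamp $\zeta$ at $0^\infty$. It acts on $\mathcal S\times\mathbb Z$, so its elements also have sections, which lie in the corresponding extension of $\Gamma_j$. The only nontrivial section of $\zeta$ at depth $j$ is the lamp $\zeta_j$, at $0^j$. We write $G_j$ for either $\Gamma_j$ or its extension, and $B_j<G_j$ for the abelian group generated by $S_j$ and, if present, $\zeta_j$. If $\chi\equiv1$, the order of $B_j$ is bounded and at least $4$. Otherwise $B_j$ has a generator of infinite order.

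\subsection{Short elements in rigid stabilizers}

Given a finite set $E$ of positive integers, a \emph{syllable} of $\Gamma_j$ is an element $s^t$ with $s\in S_j\cup\{\alpha_j\}$ and $\pm t\in E$. Lengths are measured in syllables. We say $E$ is \emph{adapted to depth $m$} in $\mathcal T_j$ if it contains $1,l_{j+1}/2,\dots,l_{j+m}/2$. A vertex is \emph{axial} if all its letters are $0$ or $y$. The subgroup $\rist(x)$ consists of the elements that act trivially off the subtree at $x$.

\begin{lemma}\label{gray}
Let $E$ be adapted to depth $m$.
\begin{enumerate}
\item For axial $z,z'$ of depth $m$, there is a word $g$ of length less than $2^m$ with $gz=z'$ and $g|_z=1$.
\item Every syllable of $\Gamma_{j+m}$ has a \emph{lift}: a word in $\Gamma_j$ that fixes $0^m$ and has this syllable as its section there. The lift has length less than $2^{m+1}$, involves at most $2m+1$ different syllables, and moves $0^m$ along a path that visits no vertex more than twice.
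\end{enumerate}
\end{lemma}
\begin{proof}
The half-turn exchanges $0$ and $y$ in the first letter. For $2\le i\le m$, a syllable $s^{l_{j+i}/2}$ does the same to the $i$-th letter of the words that begin with $0^{i-2}y$. These moves have trivial section at the vertex being moved. They are the moves of the reflected Gray code, a path from $0^m$ to $0^{m-1}y$ that visits each axial vertex once. This proves (1). A power of an element of $S_{j+m}$ lifts to a single syllable. To lift $\alpha^t$, follow the Gray path, apply $s^t$ with $s|_{0^{m-1}y}=\alpha$, and return.
\end{proof}

Call $k\in\Gamma_j$ \emph{short} at depth $m$ if $k\in\rist(0^m)$, $k$ has length at most $C^{m+1}$, and $k|_{0^m}$ has length at most $C$. Here $C$ is a large absolute constant.

\begin{lemma}\label{rigid}
Let $m_0=3$ for Neumann--Segal groups and $m_0=5$ for the Grigorchuk group. Let $E$ be adapted to depth $m+m_0$, let $w$ be axial of depth $m_0$, and let $s$ be a syllable of $\Gamma_{j+m+m_0}$. Then some product of at most $C$ commutators of elements short at depth $m$ fixes $0^mw$ and has section $s$ there.
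\end{lemma}
\begin{proof}
In a Neumann--Segal group put $u_t=\alpha^t\beta\alpha^{-t}$, $v=u_y$ and $\kappa=[\alpha,[\beta,\alpha]]$. Then $\kappa^{-1}=u_0u_1^{-1}u_2u_1^{-1}$. The element $v$ is supported on the subtrees at $0$ and $y$. On these subtrees $\kappa^{-1}$ agrees with $u_0$ if the first alphabet has at least $6$ letters, and with $u_0v$ if it has $4$. In both cases
\[
[\kappa^{-1},v^t]=[u_0,v^t]=\big([\beta,\alpha^t],[\alpha,\beta^t]\big).
\]
Since $[\alpha,\beta]=u_1u_0^{-1}$ commutes with $\beta$, we get $[v,[\kappa^{-1},v]]=(\kappa,1)$.

Let $\kappa^{(m)}$ act as $\kappa$ on the subtree at $0^m$ and trivially elsewhere. Let $w_t$ be a lift of the three-syllable word $v^t$. Then $\kappa^{(m+1)}=[w_1,[(\kappa^{(m)})^{-1},w_1]]$. By induction, $\kappa^{(m)}$ lies in $\Gamma_j$ and has length $O(4^m)$.

Hence $[(\kappa^{(m)})^{-1},w_t]$ is short. Its section at $0^my$ is $[\alpha,\beta^t]=u_1^tu_0^{-t}$, so it fixes $0^my0$ and $0^myy$, with sections $\beta^{-t}$ and $\alpha^{-t}$. Conjugating by lifts of the words in Lemma \ref{gray}(1), we get two short elements that fix $0^{m+2}$ and have sections $\alpha$ and $\beta^t$ there. Their commutator has sections $\beta^{-t}$ and $\alpha^{-t}$ one level further down. A last conjugation moves either of these to $0^mw$.

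In the Grigorchuk group, the normal closure $K$ of $(ab)^2$ has finite index and contains $K\times K$ \cite[Chapter VIII]{dlH}. Iterating the endomorphism $k\mapsto(k,1)$ of the finitely generated group $K$ shows that the copy at $0^m$ of a fixed element of $K$ is short.

For a normal subgroup $N$, let $N^*$ be the normal subgroup formed by the first-level sections of those elements of $N$ that fix the first level. From $(ab)^2=(ac,ca)$ we get $ac\in K^*$, hence $K^*\supset[\Gamma,\Gamma]$. Using also $(ad)^2=(b,b)$, we see that $[\Gamma,\Gamma]^*$ contains $[\Gamma,\Gamma]$ and $b$. Thus $[\Gamma,\Gamma]^{**}=\Gamma$ and $K^{***}=\Gamma$. It follows that five applications of $*$ take $[K,K]$ to $\Gamma$, which is the claim.
\end{proof}

\subsection{Marginals}

A \emph{system} is a sequence of countable $\Gamma_j$-sets $\Omega_j$, with maps $\Omega_j\to\Omega_{j+1}$, $\eta\mapsto\eta_x$, for $x\in X_{j+1}$, such that $(g\eta)_{gx}=g|_x\,\eta_x$. Iteration defines $\eta_z$ for every vertex $z$. Products of systems are systems. For a measure $\nu$ on $\Omega_j$, let $\nu_z$ be its image under $\eta\mapsto\eta_z$. Then
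\begin{equation}\label{push}
d_p(g|_z\,\nu_z,\nu_{gz})\le d_p(g\nu,\nu).
\end{equation}
For a probability measure $\nu$ on $\Omega_0$, put $\nu^j=\nu_{0^j}$ and $\bar\nu^j=\nu_{0^{j-1}y}$, with $\nu^0=\bar\nu^0=\nu$. Set
\[
\begin{gathered}
h_p=\max_{s\in S_0\cup\{\alpha\}}d_p(s\nu,\nu),\qquad
\epsilon_{p,j}=d_p(\nu^j,\bar\nu^j),\\
\epsilon^*_{p,j}=\sum_{i<j}(2\epsilon_{p,i}+l_{i+1}h_p).
\end{gathered}
\]
By (\ref{push}), the elements of $S_j$ move $\nu^j$ by at most $h_p$, and $\alpha_j$ moves $\bar\nu^j$ by at most $h_p$.

\begin{lemma}\label{triv}
We have $\epsilon_{p,j}\le2\epsilon_{p,j-1}+l_jh_p$. For $z$ of depth $j$ and $s\in S_j\cup\{\alpha_j\}$,
\[
d_p(\nu_z,\nu^j)\le\epsilon^*_{p,j},\qquad d_p(s^t\nu_z,\nu_z)\le4\epsilon^*_{p,j}+|t|h_p.
\]
\end{lemma}
\begin{proof}
We have $d_p(\alpha^t\nu^i,\nu^i)\le2\epsilon_{p,i}+|t|h_p$. By (\ref{push}), changing the letter that follows a prefix $0^i$ therefore moves the marginal by at most $2\epsilon_{p,i}+l_{i+1}h_p$. Changing letters one at a time gives the first two bounds. For the third, compare $\nu_z$ with $\nu^j$ or $\bar\nu^j$.
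\end{proof}

The relevant scales are
\[
\rho_n(\delta)=\max_{j\le n}l_j2^{(1/2+\delta)(n-j)},\qquad\rho_n=\rho_n(0).
\]
Note that $\rho_n\ge2^{n/2}$ and $l_j\le\rho_j\le2^{-(n-j)/2}\rho_n$ for $j\le n$. In the next two sections, no constant depends on the system or on the measure.

\section{A smoothing bound for the marginals}\label{s-smooth}

\begin{proposition}\label{smooth}
Let $1<p\le2$ and $\delta>0$. Let $\nu$ be a finite measure on $\Omega_j$, let $E=\{1,l_{j+1}/2,\dots,l_{j+n}/2\}$, and let $e(\nu)$ be the maximum of $d_p(s\nu,\nu)$ over all syllables $s$. For axial $z,z'$ of depth $n$,
\[
d_p(\nu_z,\nu_{z'})\le C_{p,\delta}\,2^{(1/2+\delta)n}e(\nu).
\]
\end{proposition}
\begin{proof}
Fix any finite $E$. Let $M_n$ be the best constant in $d_p(\nu_z,\nu_{z'})\le M_ne(\nu)$, over all systems, all measures, and all $j$ for which $E$ is adapted to depth $n$. By Lemma \ref{gray}, $M_n\le2^n$. We prove that, for $m\ge1$ and $n\ge m+m_0$,
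\begin{equation}\label{rec}
M_n\le C_p\,m2^{m/2}M_{n-m-m_0}+C_{p,m}|E|.
\end{equation}
Taking $m$ large and iterating gives $M_n\le C|E|2^{(1+\delta)n/2}$. This suffices, since $|E|\le n+1$ in the statement.

Write $\phi=\nu^{1/p}$, $e=e(\nu)$ and $x=0^m$. Norms are $\ell^p$ norms. Let $H$ be the subgroup of elements that fix $x$ and have trivial section there. It commutes with $\rist(x)$.

\emph{Smoothing.} For a finite set $\mathcal J\subset H$, put
\[
P=\frac12+\frac1{4|\mathcal J|}\sum_{\omega\in\mathcal J}(\omega+\omega^{-1}),\qquad T=P^N.
\]
On $\ell^2$ we have $0\le P\le1$ and $\|(1-\omega^{-1})f\|_2^2\le4|\mathcal J|\langle(1-P)f,f\rangle$ for $\omega\in\mathcal J$. Hence $\|T(1-\omega)\|_{2\to2}^2\le2|\mathcal J|/N$. The norm on $\ell^1$ is at most $2$. By interpolation, for any $\theta>0$ there is $N\le C_{p,\theta}|\mathcal J|$ such that
\begin{equation}\label{absorb}
\|T(1-\omega)\|_{p\to p}\le\theta\qquad(\omega\in\mathcal J).
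\end{equation}
We specify $\mathcal J$ and $\theta$ below.

\emph{A pair of short elements.} Let $k,k'$ be short at depth $m$. Lift the syllables of $k|_x$ to obtain a word $w=s_1\cdots s_L$ with $L\le C2^m$. Then $k=\omega w$ with $\omega\in H$. Put
\[
g_i=s_1\cdots s_{i-1},\qquad z_i=g_i^{-1}x,\qquad k_i=g_i^{-1}k'g_i\in\rist(z_i).
\]
Since $1-k=(1-\omega)+\omega\sum_ig_i(1-s_i)$,
\begin{equation}\label{expand}
(1-k')(1-k)T\phi=T(1-\omega)(1-k')\phi+\sum_{i=1}^LT\omega g_i(1-k_i)(1-s_i)\phi.
\end{equation}
The $z_i$ trace the path of $x$ under $w$. By Lemma \ref{gray}, the indices split into at most $Cm$ classes, in each of which the $s_i$ are equal and the $z_i$ are distinct.

Fix a class $I$, with common syllable $s$, and let $f=(1-s)\phi$. The $k_i$, $i\in I$, commute. Put $Q_i=\prod_{i'\in I,\,i'<i}\frac{1+k_{i'}}2$. The uniform convexity inequality \cite{BCL}
\[
\|f_1\|^2+(p-1)\|f_2\|^2\le\tfrac12\left(\|f_1+f_2\|^2+\|f_1-f_2\|^2\right)
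\]
gives $\|\frac{1+k_i}2Q_if\|^2+\frac{p-1}4\|(1-k_i)Q_if\|^2\le\|Q_if\|^2$. This telescopes to
\[
\sum_{i\in I}\|Q_i(1-k_i)f\|^2\le\frac{4e^2}{p-1}.
\]
By Cauchy--Schwarz, the sum in (\ref{expand}) would have norm at most $C_pm2^{m/2}e$ if we inserted $Q_i$ after $g_i$ in each term.

Now $g_iQ_ig_i^{-1}$ is an average of elements $\omega'\in H$, because $g_iz_{i'}\ne x$ when $i'\ne i$ is in the class of $i$. Put $\omega$ and all the products $\omega\omega'$ in $\mathcal J$. By (\ref{absorb}), each insertion changes its term by at most $4\theta e$, and the first term of (\ref{expand}) has norm at most $\theta C^{m+1}e$. Take $\theta$ small in terms of $m$. Then $\|(1-k')(1-k)T\phi\|\le C_pm2^{m/2}e$.

Do the same with $k,k'$ exchanged. Since $kk'-k'k=(1-k)(1-k')-(1-k')(1-k)$, the commutator $[k^{-1},k'^{-1}]$ moves $T\phi$ by at most $C_pm2^{m/2}e$.

\emph{Conclusion.} Let $x'=0^{m+m_0}$. Choose $\mathcal J$ to serve all the commutators that Lemma \ref{rigid} provides at $x'$, for all syllables. It has at most $C_m|E|$ elements, each of length at most $C_m$. So $\nu'=(T\phi)^p$ satisfies $d_p(\nu',\nu)\le C_{p,m}|E|e$. By (\ref{push}), $e(\nu'_{x'})\le C_pm2^{m/2}e$.

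Write an axial vertex of depth $n$ as $z'z''$, with $z'$ of depth $m+m_0$. Lemma \ref{gray} gives $d_p(\nu_{z'z''},\nu'_{x'z''})\le2^{m+m_0}e+d_p(\nu,\nu')$. Applying the definition of $M_{n-m-m_0}$ to $\nu'_{x'}$ proves (\ref{rec}).
\end{proof}

For a probability measure $\nu$ on $\Omega_0$, apply the proposition to $\nu^j$. Using (\ref{dist}) to bound the effect of a syllable, we obtain
\begin{align}
\epsilon_{p,j+m}&\le C2^{(1/2+\delta)m}\Big(\epsilon_{p,j}+\big(h_1\max_{i\le j+m}l_i\big)^{1/p}\Big),\label{two}\\
\epsilon_{1,j+m}&\le C2^{(1/2+\delta)m}\Big(\epsilon_{1,j}+h_1\max_{i\le j+m}l_i\Big)^{1/p}.\label{holder}
\end{align}

\begin{corollary}\label{L1}
For each $\delta>0$ there are $C$ and $p>1$ such that $\epsilon^*_{1,n}\le C(\rho_n(\delta)h_1)^{1/p}$ whenever $\rho_n(\delta)h_1\le1$.
\end{corollary}
\begin{proof}
Choose $p$ so that $\lambda=2^{(1/2+\delta)/p}$ exceeds $2^{(1+\delta)/2}$, and put $\xi=(\rho_n(\delta)h_1)^{1/p}$. Apply (\ref{two}) with $\delta/2$. For a fixed large $m$ and $j+m\le n$, it gives
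\[
\epsilon_{p,j+m}\le\tfrac12\lambda^m\epsilon_{p,j}+C\xi\lambda^{-(n-j)}.
\]
For $j<m$, (\ref{two}) and $\epsilon_{p,0}=0$ give $\epsilon_{p,j}\le C\xi\lambda^{-(n-j)}$. By induction this bound holds for all $j\le n$, with a larger $C$. Now use $d_1\le4d_p$ and sum.
\end{proof}

\section{Sharp bounds for the marginals}\label{s-sharp}

\subsection{Truncated alternating sums}

Fix $n$ and a probability measure $\nu$ on $\Omega_0$. A function of \emph{height} $t$ is a function $f$ on $\Omega_{n-t}$. Put $\|f\|=\max_z\|f\|_{L^2(\nu_z)}$, over all $z$ of depth $n-t$. Call $f$ \emph{odd} if $f(a\eta)=-f(\eta)$. The function
\[
f^\uparrow(\eta)=f(\eta_0)-f(\eta_y)
\]
has height $t+1$, is odd, and satisfies $\|f^\uparrow\|\le2\|f\|$.

Let $\gamma\in(0,1/32)$, $K\ge1$, and $t_{k+1}=t_k+\lceil\gamma t_k\rceil$, with $t_0$ a large integer. Start from an odd function $U_{t_0}=\tilde U_{t_0}$ of height $t_0$. For $t_0<t\le n$, put $\tilde U_t=U_{t-1}^\uparrow$. If $t\in\{t_1,t_2,\dots\}$, let $U_t$ be $\tilde U_t$ truncated at $\pm K2^{(1/2+\gamma)t}$. Otherwise let $U_t=\tilde U_t$. All these functions are odd.

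\begin{lemma}\label{trunc}
Suppose that $|U_{t_0}|\le\sigma2^{t_0/2}$, where $1\le\sigma\le2^{\gamma t_0}$. Suppose also that, for all $t_0\le t\le n$,
\begin{equation}\label{cost}
d_1(s^u\nu_z,\nu_z)\le C_0K^{-2}2^{-t/4}
\end{equation}
whenever $z$ has depth $j\le n-t$, $s\in S_j\cup\{\alpha_j\}$ and $|u|\le\max_{i\le n-t+1}l_i$. If $\gamma$ is a small absolute constant and $t_0$ is large in terms of $C_0$, then
\[
\begin{gathered}
|U_t|\le K2^{(1/2+2\gamma)t},\qquad\|U_t\|\le\|\tilde U_t\|\le C\sigma2^{t/2},\\
\|\tilde U_{t_{k+1}}-U_{t_{k+1}}\|\le C\sigma2^{t_{k+1}/2}2^{-\gamma^2t_k},
\end{gathered}
\]
where $C$ is an absolute constant.
\end{lemma}
\begin{proof}
The first bound holds because the supremum at most doubles at each step between truncations.

Fix $k$. Put $M=K2^{(1/2+\gamma)t_k}$, $Z_k=U_{t_k+m_0}$ and $\sigma_k=\max\{1,2^{-(t_k+m_0)/2}\|Z_k\|\}$. Let $F_m$ be the result of applying $\uparrow$ to $U_{t_k}$ a total of $m$ times, without truncation, where $m_0\le m\le t_{k+1}-t_k+m_0$ and $t_k+m\le n$. Then
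\[
F_m(\eta)=\sum_x\pm Z_k(\eta_x),\qquad Z_k(\eta_x)=\sum_w\pm U_{t_k}(\eta_{xw}).
\]
Here $x$ runs over the $2^{m-m_0}$ axial vertices of depth $m-m_0$, and $w$ over those of depth $m_0$.

By Lemmas \ref{rigid} and \ref{gray}, some element of $\rist(x)$ of length at most $C^m$ fixes $xw$ and has section $a$ there. It changes the sign of $U_{t_k}(\eta_{xw})$ and fixes $Z_k(\eta_{x'})$ for all $x'\ne x$. Consider a product of $q\le4$ factors $Z_k(\eta_x)$ in which some $x$ occurs exactly once, and expand that factor over $w$. By (\ref{cost}), the mean of the product under any $\nu_z$ is at most $C_0C^mK^{-2}2^{-t_k/4}M^q$ in absolute value.

There are at most $16^m$ such products in the expansions of $F_m^2$ and $F_m^4$. Since $m\le2\gamma t_k$ and $\gamma$ is small, their total contribution is at most $2^{7t_k/8}M^{q-2}$. The remaining terms of $F_m^4$ are at most $3\cdot4^m$ in number, and each has mean at most $4^{m_0}M^2\|Z_k\|^2$. Therefore
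\[
\|F_m\|^2\le2^{t_k+m}\sigma_k^2(1+2^{-t_k/8}),\qquad
\|F_m^2\|^2\le C4^mM^22^{t_k}\sigma_k^2.
\]

Now take $m=t_{k+1}-t_k\ge\gamma t_k$, so that $F_m=\tilde U_{t_{k+1}}$. The truncation threshold is $T=2^{(1/2+\gamma)m}M$. The discarded part $D=\tilde U_{t_{k+1}}-U_{t_{k+1}}$ satisfies $|D|\le F_m^2/T$, so
\[
\|D\|\le C\sigma_k2^{t_{k+1}/2}2^{-\gamma^2t_k}.
\]
Since $\|Z_{k+1}-F_{m+m_0}\|\le2^{m_0}\|D\|$, we get
\[
\sigma_{k+1}\le\sigma_k\big(1+2^{-t_k/8}+C2^{-\gamma^2t_k}\big).
\]
Thus $\sigma_k\le2\sigma_0\le C\sigma$ for all $k$. This gives the claims, except at the heights $t_k\le t<t_k+m_0$, which follow from $\|f^\uparrow\|\le2\|f\|$.
\end{proof}

\subsection{The case $p=2$}

\begin{proposition}\label{L2}
There is a constant $A$ such that $\epsilon_{2,n}\le A\rho_nh_2$ for all $n$, all systems and all $\nu$. Consequently $\epsilon^*_{2,n}\le C\rho_nh_2$.
\end{proposition}
\begin{proof}
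We use induction on $n$, for all systems at once. We choose $t_0$ first and then $A\ge1$. Constants written $c,C$ depend on neither. For $n\le t_0$, the claim follows from Lemma \ref{triv} once $A$ is large.

Suppose that the claim holds below $n$ and fails at $n$ for $\nu$. Replace $\nu$ by its $N$-th tensor power, where $N=\lceil\epsilon_{2,n}^{-2}\rceil$. The new measure satisfies
\[
\epsilon_{1,n}\ge\epsilon_{2,n}^2\ge2-2e^{-1/2}>3/4,\qquad\rho_nh_2\le2/A.
\]
By the induction hypothesis, $\epsilon_{2,n-t}\le2\cdot2^{-t/2}$ for $t\ge1$. By Lemma \ref{triv}, (\ref{cost}) holds with $K=1$ and an absolute constant $C_0$.

\emph{The starting function.} Put $\sigma=2^{\gamma^2t_0/2}$ and $j=n-t_0+1$. Apply (\ref{holder}) from level $j$ to level $n$, with $p(1/2+\delta)\le(1+\gamma^2)/2$. This gives
\[
\epsilon_{1,j}\ge c\,\sigma^{-1}2^{-t_0/2}-C/A.
\]
Let $\xi$ be the sign of $\nu^j-\bar\nu^j$, and put $U_{t_0}=\frac12\sigma2^{t_0/2}\xi^\uparrow$. Since $\nu^{j-1}(\xi^\uparrow)=\epsilon_{1,j}$,
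\begin{equation}\label{signal}
\nu^{n-t_0}(U_{t_0})\ge c-C_{t_0}/A.
\end{equation}
Define $U_t$ and $\tilde U_t$ as above. We have $(\nu^{n-t}-\bar\nu^{n-t})(U_t)=\nu^{n-t-1}(\tilde U_{t+1})$ for $t<n$, and $\nu^0=\bar\nu^0$. Hence
\begin{equation}\label{tele}
\nu^{n-t_0}(U_{t_0})=\sum_{t=t_0}^n(\nu^{n-t}-\bar\nu^{n-t})(\tilde U_t-U_t)+\sum_{t=t_0}^n\bar\nu^{n-t}(\tilde U_t).
\end{equation}

\emph{The first sum.} By (\ref{dist}) and Lemma \ref{trunc}, it is at most
\[
C\sigma\sum_{k\ge0}2^{-\gamma^2t_k}\le C2^{-\gamma^2t_0/2}.
\]

\emph{The second sum.} Since $U_{t_0}$ is odd and $\alpha$ moves $\bar\nu^{n-t_0}$ by at most $h_2$, the term $t=t_0$ is at most $C_{t_0}\rho_nh_2$. For $t>t_0$, put $l=l_{n-t+1}$ and
\[
J(\eta)=\sum_{0\le i<l/2}U_{t-1}(\eta_i).
\]
Then $\tilde U_t=J-J\circ\alpha^{-1}$, so
\[
|\bar\nu^{n-t}(\tilde U_t)|\le h_2\big(\|J\|+\|J\circ\alpha^{-1}\|\big).
\]
Choose $s\in S_{n-t}$ with $s|_y=\alpha$, and put $l'=l_{n-t+2}$. The element $\alpha^{i+y}s^{l'/2}\alpha^{-i-y}$ changes the sign of $U_{t-1}(\eta_i)$ and fixes $\eta_{i'}$ for $i'\ne i,i+y$. So (\ref{cost}) bounds the off-diagonal terms of $J^2$, and we get
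\[
\|J\|\le C\sqrt l\,\sigma2^{t/2}+Cl\,2^{(3/8+2\gamma)t}.
\]
The same bound holds for $J\circ\alpha^{-1}$. As $l\le2\rho_n2^{-t/2}$, the sum of these bounds over $t\le n$ is at most $C\sigma\sqrt{\rho_n}\,2^{n/4}+C\rho_n\le C\sigma\rho_n$. Thus the second sum in (\ref{tele}) is at most $C_{t_0}\rho_nh_2\le C_{t_0}/A$.

Comparing with (\ref{signal}), we find $c\le C2^{-\gamma^2t_0/2}+C_{t_0}/A$. This is false if $t_0$, and then $A$, are large enough.
\end{proof}

\subsection{The case $p=1$ for constant sequences}

\begin{proposition}\label{const}
If $l_n=l\ge4$ for all $n$, there is $A=A(l)$ such that $\epsilon_{1,n}\le A(2^{n/2}h_1)^{1/2}$ for all $n$.
\end{proposition}
\begin{proof}
Assume the bound up to $n$, and put $\lambda=A(2^{(n+1)/2}h_1)^{1/2}$. We must show $\epsilon_{1,n+1}\le\lambda$. By Lemma \ref{triv} and the bound $d_1\le2$, we may assume $n\ge t_0$ and $0<\lambda\le2$. By the same lemma, (\ref{cost}) holds with $K^2=2/\lambda$ and $C_0=C_0(l)$.

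The sign $\xi$ of $\nu^n-a\nu^n$ is odd, and $2\nu^n(\xi)=d_1(a\nu^n,\nu^n)\ge\epsilon_{1,n+1}$. Put $U_0=2^{-t_0/2}\xi$ and $U_t=U_{t-1}^\uparrow$ for $t\le t_0$. Then continue as in Lemma \ref{trunc}, with $\sigma=1$. Define also $U'_0=0$, and let $U'_t$ be the function
\[
U'_{t-1}(\eta_0)-U_{t-1}(\eta_y),
\]
truncated at the same heights and thresholds as $U_t$. The element $b=\beta^{l/2}$ satisfies $b=(b,a)$. By induction, $U'_t(b\eta)=-U'_t(\eta)$.

Finally, truncate $U_n$ and $U'_n$ at $\pm LK2^{n/2}$, with $L$ a large constant, and call the results $U$ and $U'$. Since $a$ changes the sign of $U$, and $b$ that of $U'$,
\[
|\nu(U)|+|\nu(U')|\le lLK2^{n/2}h_1\le2lL\lambda/A^2.
\]

Before truncation, the difference of the two functions of height $t$ is $(U_{t-1}-U'_{t-1})(\eta_0)$. So the difference never exceeds $2^{-t_0/2}$ in absolute value. Moreover $U-U'=2^{-t_0/2}\xi(\eta_{0^n})$, unless $|U_n(\eta)|$ or one of the $|\tilde U_{t_k}(\eta_{0^{n-t_k}})|$, $k\ge1$, exceeds half its threshold. By Lemma \ref{trunc} and Chebyshev's inequality, this event has probability at most $C\lambda(2^{-2\gamma t_0}+L^{-2})$. Therefore
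\[
\nu^n(\xi)\le\lambda\left(2^{t_0/2}\cdot2lL/A^2+C2^{-2\gamma t_0}+CL^{-2}\right).
\]
This is at most $\lambda/2$ if $t_0$ and $L$, and then $A$, are large.
\end{proof}

\begin{remark}\label{twos}
Suppose only that $l_j\ge4$ for $j>j_0$. By Lemma \ref{triv}, the generators of $\Gamma_{j_0}$ move $\nu^{j_0}$ by at most $Ch_p$, and $\epsilon_{p,j}\le Ch_p$ for $j\le j_0$. Applying Corollary \ref{L1} and Proposition \ref{L2} to $\nu^{j_0}$ shows that both remain valid. From now on we allow such sequences, and constants may depend on the sequence.
\end{remark}

\section{Lower bound for $\Lambda$}\label{s-low}

We need a function of small energy on the $n$-th level of $\mathcal T_0$. Put $u_0=0$ and
\[
u_n(z0)=\tfrac12u_{n-1}(z),\qquad u_n(zy)=1-\tfrac12u_{n-1}(z),
\]
with $u_n(zt)=\frac12$ for all other letters $t$. Then $u_n(0^n)=0$ and $u_n(0^{n-1}y)=1$. For $n\ge2$, at least half the values of $u_n$ lie in $[\frac14,\frac34]$. Also $u_n=\frac12$ at all children of $0^{n-2}y$, and these are the only vertices whose last letter a generator can change. So the energy is halved at each step, and for every generator $s$,
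\begin{equation}\label{energy}
\sum_z|u_n(sz)-u_n(z)|^2\le C2^{-n}.
\end{equation}

\begin{proposition}\label{low}
Let $p\in\{1,2\}$ and $n\ge2$. Put $\varrho=\rho_n$ if $p=2$, or if the sequence is constant and at least $4$. Otherwise put $\varrho=\rho_n(\delta)$, for a fixed $\delta>0$. Let $r\ge\max\{32,\varrho\}$ and $m=\min\{r,l_{n+1}\}$. Then $\Lambda_{p,G}(v)\ge(c/r)^p$ in each of the following cases:
\begin{enumerate}
\item[(a)] $\log v\le cV_n2^nr^{-2}\chi(r)$;
\item[(b)] $m\ge32$ and $\log v\le cV_nm^3r^{-2}\chi(r)$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $c_1$ be a small constant. Let $\mu$ be a finitely supported probability measure on $G$ with $d_p(s\mu,\mu)\le c_1/r$ for all generators. We bound its entropy from below.

\emph{Windows.} For a vertex $w$, let $w+i$ be obtained by adding $i$ to the last letter. This operation commutes with the action of $G$. The \emph{window} at $w$ is $\{w,\dots,w+L-1\}$. We choose $L$, a level $N$, and a probability measure $\pi$ on that level as follows, and write $D=\max_sd_2(s\pi,\pi)$.

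In case (a), take $N=n$, $L=1$, and $\pi$ proportional to $\min\{u_n,1-u_n\}^2$. By (\ref{energy}), $D^2\le C2^{-n}/V_n$.

In case (b), take $N=n+1$, $L=\lfloor m/8\rfloor$, and $\pi(zt)$ proportional to $\min\{t,L-t\}^2$ for $0\le t\le L$, and zero otherwise. A generator changes last letters above at most one $z$, and only by $\pm1$. So $D^2\le C/(V_nm^2)$.

In both cases, the windows with $\pi(w)>0$ avoid $0^N$ and $0^{N-1}y$.

\emph{Sampling.} For $g\in G$, put
\[
Y(g,w)=(x,g|_x,\dots,g|_{x+L-1}),\qquad x=g^{-1}w.
\]
If $\pi(w)>0$, every generator $s$ has trivial sections on the window. Hence $Y(sg,sw)=Y(g,w)$.

Let $g\sim\mu$ and $w_1,w_2,\ldots\sim\pi$ be independent. Put $Y_i=Y(g,w_i)$, $x_i=g^{-1}w_i$, and $k=\lceil(c_1/rD)^2\rceil$. Since $Y_i$ is determined by $g$ and its own first entry $x_i$, the chain rule for mutual information gives
\begin{equation}\label{chain}
\log|\operatorname{supp}\mu|\ge\sum_{i\le k}I(g;Y_i\mid Y_{<i})\ge\sum_{i\le k}H(Y_i\mid x_i,w_i,Y_{<i}).
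\end{equation}

Fix $i\le k$, and let $\nu$ be the law of $(Y_{<i},g)$. We view it in the system whose points at level $j$ are triples: a value of $Y_{<i}$, a vertex of depth $j$, and an element of $G_j$. The group $G_j$ acts by left multiplication on the last entry, and
\[
\eta_z=(Y_{<i},\,g^{-1}z,\,g|_{g^{-1}z}).
\]
The map that sends $\mu\otimes\pi^{\otimes(i-1)}$ to $\nu$ sends $s\mu\otimes(s\pi)^{\otimes(i-1)}$ to $s\nu$. Therefore, for all generators of $G$,
\[
d_p(s\nu,\nu)\le c_1/r+4\sqrt{i-1}\,D\le5c_1/r.
\]
By Proposition \ref{L2}, Proposition \ref{const} or Corollary \ref{L1}, $\epsilon^*_{p,n}$ is as small as we wish when $c_1$ is small.

\emph{Entropy of a sample.} Choose a set $\mathcal B\subset B_N$ of $q\ge4$ elements, each a product of at most $r$ generators, with $\log q\ge\chi(r)$. Fix $w$ with $\pi(w)>0$, and one of the $L$ sections in $Y(g,w)$. We claim that multiplying this section on the left by any $b\in\mathcal B$ moves the law of $(Y_{<i},Y(g,w))$ by at most $1/2$ in $d_1$.

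In case (a), this law is $\nu_w$, and $d_p(b\nu_w,\nu_w)\le2\epsilon^*_{p,n}+5c_1$.

In case (b), let the chosen section correspond to the vertex $zt$ of the window, so that $0<t<m/4$. The law is an image of $\nu_z$. Choose $\tilde b\in B_n$, a product of at most $r$ generators, with $\tilde b|_0=b$. Since $z(t+y)$ is outside the window, the multiplication is induced by $\alpha^t\tilde b\alpha^{-t}$. By Lemma \ref{triv}, this element moves $\nu_z$ by at most $C(\epsilon^*_{p,n}+c_1)$. The claim follows in both cases.

Let $\mathcal A$ be the event that the chosen section takes a value whose conditional probability, given all the other entries, exceeds $q^{-1/2}$. There are at most $\sqrt q$ such values. So the average of the $q$ translates of the law gives $\mathcal A$ mass at most $q^{-1/2}\le1/2$. By the claim, $\mathcal A$ has probability at most $3/4$. Hence the conditional entropy of the section, given all the other entries, is at least $\frac18\log q$.

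By the chain rule, each term on the right of (\ref{chain}) is at least $\frac L8\log q$. Thus $\log|\operatorname{supp}\mu|\ge kL\chi(r)/8$. Inserting the bounds on $D$ gives (a) and (b).
\end{proof}

\section{Upper bound for $\Lambda$}\label{s-up}

\begin{proposition}\label{up}
Let $n\ge2$ and $r\ge32$. We have $\Lambda_{2,G}(v)\le C/r^2$ in each of the following cases:
\begin{enumerate}
\item[(a)] the sequence is slow, $n=\lfloor2\log_2r\rfloor$, and $\log v\ge CV_n\chi(r)$;
\item[(b)] $r\le l_{n+1}$ and $\log v\ge CV_nr\log r$.
\end{enumerate}
\end{proposition}
\begin{proof}
Embed $G$ in $G_n^{V_n}\rtimes A_n$, where $A_n$ is the permutation group induced on level $n$. We have $\log|A_n|\le\sum_{j\le n}V_{j-1}\log l_j\le2V_n$. Given nonnegative unit vectors $f_z\in\ell^2(G_n)$, define on this larger group
\[
F(g)=\prod_zf_z(g|_{g^{-1}z}).
\]
By the subadditivity of $d_2^2$,
\begin{equation}\label{prod}
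\|sF-F\|_2^2\le\|F\|_2^2\sum_z\big\|s|_zf_z-f_{sz}\big\|_2^2.
\end{equation}
Restricting $F$ to a suitable coset of $G$ gives a test function on $G$ with the same bound, up to a constant.

Let $f^B$ be a nonnegative unit vector on $B_n$ that each generator of $B_n$ moves by at most $C/r$, with $\log|\operatorname{supp}f^B|\le C\chi(r)$. To construct one, write $B_n$ as a quotient of $\mathbb Z^3$, push forward the normalized square of a product of tent functions of width $r$, and take the square root.

(a) Let $f^A$ be the normalized indicator of $\langle\alpha_n\rangle$. Let $f_z$ be the normalization of $(1-u_n(z))f^B+u_n(z)f^A$. In (\ref{prod}), for $s\neq\alpha^{\pm1}$, the vertex $0^n$ contributes at most $C/r^2$ and $0^{n-1}y$ contributes $0$. All other terms are controlled by (\ref{energy}). Finally $\log|\operatorname{supp}f_z|\le C\chi(r)$.

(b) Let all $f_z^2$ be the law of
\[
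\alpha^t\prod_{|i|\le r/8}\alpha^ib_i\alpha^{-i}.
\]
Here the $b_i$ have law $(f^B)^2$, the law of $t$ is a normalized squared tent on $[-r/8,r/8]$, and all are independent. The factors in the product commute. Left multiplication by $\alpha$ shifts $t$, and left multiplication by $b\in B_n$ replaces $b_{-t}$ with $bb_{-t}$. So the generators of $G_n$ move $f_z$ by at most $C/r$. At most two terms of (\ref{prod}) are nonzero, and $\log|\operatorname{supp}f_z|\le Cr\log r$.
\end{proof}

\section{Neumann--Segal groups and the Grigorchuk group}\label{s-main}

\begin{theorem}\label{main}
Let $\Gamma$ be the first Grigorchuk group, or a cyclic Neumann--Segal group whose sequence is slow or fast and satisfies $l_n\ge4$ for large $n$. Let $G$ be $\Gamma$ or $\mathbb Z\wr_{\mathcal S}\Gamma$, and define $W$ by (\ref{W}).
\begin{enumerate}
\item The profile $\Lambda_{2,G}$ and the return probability $\Phi_G$ are given by (\ref{result}).
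\item For every $\epsilon>0$, $\ c_\epsilon\Lambda_{2,G}^{1/2+\epsilon}\le\Lambda_{1,G}\le4\Lambda_{2,G}^{1/2}$.
\item If $l_n=l\ge4$ for all $n$, or if $l_{n+1}\ge\theta l_n$ for large $n$ with $\theta>\sqrt2$, then $\Lambda_{1,G}^2\asymp\Lambda_{2,G}$.
\end{enumerate}
\end{theorem}
\begin{proof}
The function $W$ is nondecreasing and satisfies
\begin{equation}\label{grow}
W(\lambda r)\ge c\lambda W(r)\qquad(\lambda\ge1).
\end{equation}
Let $r$ be large, and let $n$ be as in (\ref{W}). In both cases $\rho_n\le Cr$, and in the fast case $l_{n+1}>r$. Apply Proposition \ref{low} with $Cr$ in place of $r$, and Proposition \ref{up}. We use parts (a) in the slow case and parts (b) in the fast case. This gives
\[
\begin{aligned}
\Lambda_{2,G}(v)&\ge c/r^2&&\text{if }\log v\le cW(r),\\
\Lambda_{2,G}(v)&\le C/r^2&&\text{if }\log v\ge CW(r).
\end{aligned}
\]
By (\ref{grow}), $\Lambda_{2,G}\asymp R^{-2}$.

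Now put $\log v=t/r_t^2$. The definition of $r_t$ and (\ref{grow}) give $R(v)\asymp r_t$, so $t\Lambda_{2,G}(v)\asymp\log v$. Apply the first bound of (\ref{heat}) to $v$, and the second to a small power of $v$. This proves (1).

Since $2^{n/2}\le\rho_n\le Cr$, we have $\rho_n(\delta)\le Cr^{1+2\delta}$. So Proposition \ref{low} gives $\Lambda_{1,G}(v)\ge cr^{-1-2\delta}$ whenever $\log v\le cr^{-4\delta}W(r)$. By (\ref{grow}), this condition holds if $R(v)\le cr^{1-4\delta}$. Taking $\delta$ small proves (2).

Under the hypotheses of (3), the quantity $\varrho$ of Proposition \ref{low} is at most $Cr$ for $p=1$; in the second case choose $\delta$ with $2^{1/2+\delta}<\theta$. Hence $\Lambda_{1,G}\ge c/R$.
\end{proof}

\begin{example}
For the Grigorchuk group, $W(r)\asymp r^2$, which gives (\ref{grig}). For its extension, $-\log\Phi_G(t)\asymp\sqrt{t\log t}$.
\end{example}

\begin{example}
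If $l_n=l\ge4$ for all $n$, then $\log\mbox{F\o l}_\Gamma(r)\asymp r^{2\log_2l}$. With $\tau=\log l/\log2l$,
\[
-\log\Phi_\Gamma(t)\asymp t^\tau,\qquad-\log\Phi_{\mathbb Z\wr_{\mathcal S}\Gamma}(t)\asymp t^\tau(\log t)^{1-\tau}.
\]
\end{example}

\begin{example}
Let $l_n=2n^d$ with $d\ge1$, or $l_n=2^{1+\lfloor n^\gamma\rfloor}$ with $0<\gamma<1$. Let $n$ be the least integer with $nV_n\ge\log v$. The bounds of \cite{SZ} place the $L^2$-profile of the extension between $c4^{-n}$ and $C2^{-n}$. Theorem \ref{main} gives, for both $\Gamma$ and its extension,
\[
\Lambda_{2,G}(v)\asymp2^{-n},\qquad\Lambda_{1,G}(v)=2^{-(1/2+o(1))n}.
\]
\end{example}

\begin{example}
Let $l_n=2\lceil\theta^n\rceil$ with $\theta>1$, and let $n$ be the least integer with $V_n\ge\log v$. Then
\[
\Lambda_{2,G}(v)\asymp\max\{2,\theta^2\}^{-n}.
\]
So the behavior changes at $\theta=\sqrt2$.
\end{example}

\begin{remark}
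For unbounded sequences, $W$ is the same for $\Gamma$ and for $\mathbb Z\wr_{\mathcal S}\Gamma$. In particular, the estimates of \cite[Theorem 6.15, Corollary 6.16]{SZ} all hold for $\Gamma$ itself. This was left open in \cite[Remark 6.17]{SZ}.
\end{remark}

\end{document}
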